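\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\wh{\widehat}
\def\G{\Gamma}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\CC{\mathbb C}
\def\F{\mathbb F}
\def\HH{\mathbb H}
\def\C{\mathcal C}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\OO{\mathcal O}
\def\bG{\mathbf G}
\def\p{\mathfrak p}
\def\PP{\mathfrak P}
\def\ssm{\smallsetminus}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

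\title{Profinite degree, volume, and strict rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Gromov--Thurston theorem on degrees of maps to arbitrary homomorphisms between profinite completions. Let $M$ be a compact oriented 3-manifold with empty or toral boundary, and let $N$ be a hyperbolic 3-manifold of finite volume. A homomorphism $\Phi:\wh{\pi_1M}\to\wh{\pi_1N}$ that respects the boundary has a degree in $\wh\Z$. We prove that this degree is an ordinary integer and that $|\deg\Phi|\vol(N)\le\vol(M)$. If $M$ is hyperbolic, $N$ has cusps and equality holds, then $\Phi$ is conjugate to the map induced by a covering. In particular, volume is strictly increasing when hyperbolic knots are ordered by inclusion of their sets of finite quotients, marked by meridian and longitude.
\end{abstract}

\maketitle

\section{Introduction}

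This article concerns what can be deduced about two 3-manifolds when the finite quotients of one fundamental group appear among those of the other.

The case where the two sets of finite quotients coincide has been studied intensively. Bridson and Reid \cite{BR} showed that the figure-eight knot complement is determined among compact 3-manifolds by the profinite completion of its fundamental group. Liu \cite{Liu1} showed that every hyperbolic 3-manifold of finite volume is determined up to finite ambiguity. Recently Xu \cite{Xu} removed the ambiguity, and proved that $\mathrm{Out}(\wh\G)\cong\mathrm{Out}(\G)$ for every lattice $\G<\PSL(2,\CC)$; see also \cite{Han} and \cite{Hou}. Xu's theorem is the profinite form of Mostow rigidity.

Mostow rigidity is a special case of a theorem of Gromov and Thurston \cite[Chapter 6]{Th} about arbitrary maps. A proper map $f:M\to N$ between hyperbolic 3-manifolds satisfies $|\deg f|\vol(N)\le\vol(M)$, and equality forces $f$ to be homotopic to a covering. The second assertion is known as strict rigidity. We shall prove that the inequality holds for maps that exist only at the level of finite quotients, and that for manifolds with cusps strict rigidity holds too.

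All our 3-manifolds are compact, connected and oriented, and their boundaries are (possibly empty) unions of tori. We call such a manifold \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. For any $M$ we write $\vol(M)=v_3\|M\|$, where $\|M\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. This is the usual volume when $M$ is hyperbolic.

A continuous homomorphism $\Phi:\wh{\pi_1M}\to\wh{\pi_1N}$ is \emph{proper} if it sends each peripheral subgroup into a conjugate of the closure of a peripheral subgroup. The condition is vacuous when $M$ is closed. If $N$ is hyperbolic, then comparing fundamental classes in the homology of finite quotients defines a profinite integer $\deg\Phi\in\wh\Z$ (see \S\ref{ss:degree}). We do not assume that $\Phi$ is injective or surjective.

\begin{thmA}\label{A}
Let $M$ be a 3-manifold, let $N$ be a hyperbolic 3-manifold and let $\Phi:\wh{\pi_1M}\to\wh{\pi_1N}$ be proper. Then $\deg\Phi\in\Z$ and
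$$|\deg\Phi|\,\vol(N)\le\vol(M).$$
\end{thmA}

\begin{thmA}\label{B}
Suppose in addition that $M$ is hyperbolic and that $\partial N\ne\emptyset$. If $|\deg\Phi|\vol(N)=\vol(M)$, then $\Phi$ is conjugate in $\wh{\pi_1N}$ to the homomorphism induced by a covering $M\to N$.
\end{thmA}

Theorem \ref{A} is not explained by the existence of an underlying map, since there are homomorphisms of degree one that are not induced by any map (Example \ref{e:wild}). For isomorphisms, Theorem \ref{B} gives a new proof of Xu's theorem for manifolds with cusps (Remark \ref{r:xu}). We do not know whether Theorem \ref{B} holds when $N$ is closed.

The proof of Theorem \ref{A} also yields a common generalisation of Liu's finiteness theorem \cite{Liu1} and of Soma's theorem \cite{Soma} on maps of non-zero degree.

\begin{corollary}\label{c:finite}
For each 3-manifold $M$, only finitely many hyperbolic 3-manifolds $N$ admit a proper homomorphism $\wh{\pi_1M}\to\wh{\pi_1N}$ of non-zero degree.
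\end{corollary}

For knots, these results can be stated without mentioning profinite groups. Given an oriented knot $K\subset S^3$, let $\C^+(K)$ be the set of isomorphism classes of triples $(Q,m,l)$, where $Q$ is a finite quotient of $\pi_1(S^3\ssm K)$ and $m,l$ are the images of the meridian and longitude. We write $\vol(K)$ for the volume of the exterior of $K$.

\begin{corollary}\label{c:knots}
Let $J$ and $K$ be hyperbolic knots with $\C^+(J)\subseteq\C^+(K)$. Then either $\vol(J)<\vol(K)$ or else $J$ and $K$ are equivalent. For each $K$ there are only finitely many such $J$.
\end{corollary}

Only a small family of finite groups is needed for the volume inequality. For a closed 3-manifold $M$ and a prime $p$, define
$$\mathcal D_p(M)=\{f_*[M]\ :\ f\in\Hom(\pi_1M,\PGL(2,\F_p))\}\ \subseteq\ H_3(\PGL(2,\F_p),\Z).$$
This is the support of the Dijkgraaf--Witten invariant \cite{DW}.

\begin{thmA}\label{Cthm}
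Let $M$ and $N$ be closed 3-manifolds, with $N$ hyperbolic. If $\mathcal D_p(N)\subseteq\mathcal D_p(M)$ for all but finitely many $p$, then $\vol(N)\le\vol(M)$. In particular, the sets $\mathcal D_p$ determine the volume of a closed hyperbolic 3-manifold.
\end{thmA}

At the end of the paper we give a formula for the volume in terms of the profinite completion alone (Theorem \ref{D}).

To prove Theorem \ref{A} we compose $\Phi$ with the $p$-adic completions of the holonomy of $N$, and compare the resulting representations of $\pi_1M$ with the class of $N$ in algebraic $K$-theory (cf.~\cite{NY}). The idea of comparing regulators across a profinite isomorphism is due to Liu \cite{Liu2}. He used the $p$-adic regulator, and had to assume a conjecture about its injectivity. We use $\ell$-adic Chern classes with $\ell\ne p$, let $p$ vary, and apply Chebotarev's theorem. That step is in the spirit of the support problem \cite{CS}; related uses of reduction modulo primes appear in \cite{Rez} and \cite{CGZ}.

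When equality holds, volume rigidity shows that one of our representations of $\pi_1M$ is discrete and faithful. This controls $\Phi$ only on congruence quotients, and the main step in the proof of Theorem \ref{B} is to get beyond them. We do so with Eisenstein series, which we use to construct cohomology classes as Harder does \cite{Har}. Their constant terms can be transported by $\Phi$ because they are cohomological. They are also absolutely convergent sums over the \emph{discrete} set of cusp points, and so they locate that set inside its profinite completion.

\section{Preliminaries concerning degree, cusps and volume}

Throughout, $N$ is hyperbolic, $\G=\pi_1N$ is identified with a lattice in $\PSL(2,\CC)$, and $P_1,\dots,P_r$ represent the conjugacy classes of peripheral subgroups. The components of $\partial M$ are denoted $T_a$. A bar over a subgroup denotes its closure in $\wh\G$. Homology has integer coefficients unless we say otherwise, and the homology of a matrix group is that of the underlying discrete group. We write $\bG$ for the group scheme $\PGL_2$, so $\bG(\CC)=\PSL(2,\CC)$, and $U<\bG$ for the upper unipotent subgroup.

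\subsection{Degree}\label{ss:degree}
The group $\G$ is good in the sense of Serre, and $\overline{P}_i\cong\wh\Z^2$; see \cite{AFW}. The data of a proper homomorphism $\Phi:\wh{\pi_1M}\to\wh\G$ will include a choice of indices $i(a)$ and elements $g_a\in\wh\G$ with
$$\Phi(\pi_1T_a)\subseteq g_a\overline P_{i(a)}g_a^{-1}.$$

For a finite quotient $q:\G\to Q$, let $H_3(Q,\{qP_i\})$ be the relative homology of the map of classifying spaces $\coprod_iB(qP_i)\to BQ$. This is a finite group. The fundamental class of $N$ has an image $[N]_q$ in it, and $q\Phi$ together with the elements $q(g_a)$ defines an image $[M]_q$ of the fundamental class of $M$. By goodness and the five lemma,
$$\varinjlim H^3(Q,\{qP_i\};\Q/\Z)\cong H^3(N,\partial N;\Q/\Z).$$
Dually, $\varprojlim H_3(Q,\{qP_i\})$ is a copy of $\wh\Z$ generated by $([N]_q)$. We define $\deg\Phi$ to be the unique $d\in\wh\Z$ such that
\begin{equation}\label{e:deg}
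[M]_q=d\,[N]_q\quad\text{for all }q.
\end{equation}
If $r>0$, the boundary map shows that $d$ is the sum of the determinants of the induced maps $\wh{\pi_1T_a}\to\overline P_1$, taken over those $a$ with $i(a)=1$. In particular $d=0$ if $M$ is closed and $N$ is not.

\subsection{Cusp points}\label{ss:cusps}
The group $\bG(\CC)$ acts transitively on $(\CC^2\ssm0)/\pm1$, and the stabiliser of the first basis vector $e_1$ is $U(\CC)$. Let $\X\subset\mathbb P^1(\CC)$ be the set of parabolic fixed points of a torsion-free lattice. A \emph{decoration} of $\X$ is an equivariant lift $\xi:\X\to(\CC^2\ssm0)/\pm1$. Decorations exist because the stabilisers are unipotent.

For our lattice $\G$ we have $\X=\coprod\G/P_i$, and we fix a decoration. This set is dense in the profinite space
$$\wh\X=\coprod_i\wh\G/\overline P_i.$$
We call the translates $g\X$, with $g\in\wh\G$, the \emph{leaves} of $\wh\X$. The stabiliser in $\wh\G$ of $x\in\X$ is $\overline\G_x$. Two points of $\X$ in the same $\wh\G$-orbit are in the same $\G$-orbit, so $x\in g\X$ if and only if $g\in\overline\G_x\G$.

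We need a theorem of Minasyan and Mineh \cite{MM}: in a finitely generated Kleinian group, every product of finitely many finitely generated subgroups is closed in the profinite topology.

\begin{lemma}\label{l:solve}
Let $A_1,\dots,A_k<\G$ be finitely generated and let $\gamma\in\G$. If the equation $u_1\cdots u_k=\gamma$ has only finitely many solutions with $u_i\in A_i$, then it has no further solutions with $u_i\in\overline A_i$.
\end{lemma}

\begin{proof}
Take a solution with $u_i\in\overline A_i$ and an open normal subgroup $W<\wh\G$. Choose $a_i\in A_i\cap u_iW$ and put $A_i'=A_i\cap W$. Then $\gamma$ lies in the closure of $a_1A_1'\cdots a_kA_k'$. This set is a translate of a product of finitely generated subgroups, so it contains $\gamma$. Thus $(u_i)$ is a limit of solutions in $\prod A_i$, and these form a finite set.
\end{proof}

\begin{lemma}\label{l:leaves}${}$
\begin{enumerate}
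\item If $g\in\wh\G$ and $g\X\cap\X$ contains two points, then $g\in\G$. In particular, two distinct points of $\wh\X$ lie on at most one leaf.
\item If each pair of three distinct points of $\wh\X$ lies on a leaf, then all three lie on one leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call the points $x_1,x_2$. Then $g=u_1\gamma_1=u_2\gamma_2$ with $u_i\in\overline\G_{x_i}$ and $\gamma_i\in\G$, so $u_2^{-1}u_1=\gamma_2\gamma_1^{-1}$. This equation has at most one solution with $u_i\in\G_{x_i}$, because $\G_{x_1}\cap\G_{x_2}=1$. By Lemma \ref{l:solve}, $u_1\in\G$.

(2) We may assume that $x_1,x_2\in\X$. The third point is $x_3=u_1y_1=u_2y_2$, with $u_i\in\overline\G_{x_i}$ and $y_i\in\X\ssm\{x_i\}$. Choose $\gamma\in\G$ with $y_2=\gamma y_1$. Then
$$u_2^{-1}u_1u_3=\gamma\quad\text{for some }u_3\in\overline\G_{y_1}.$$
Consider a solution $(v_1,v_2,v_3)$ of this equation in the discrete stabilisers, and put $y=v_1y_1=v_2y_2$. Since $v_i$ fixes $\xi(x_i)$, we have
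$$\det(\xi(x_i),\xi(y))=\pm\det(\xi(x_i),\xi(y_i)),\qquad i=1,2.$$
The vectors $\xi(x_1),\xi(x_2)$ are independent, so there are finitely many possibilities for $y$. Each determines the solution, because $\G_{x_i}$ acts freely on $\X\ssm\{x_i\}$. By Lemma \ref{l:solve}, $u_1\in\G$, whence $x_3\in\X$.
\end{proof}

\subsection{Volumes of representations}\label{ss:vol}
The signed volume of geodesic simplices in $\HH^3$ defines a continuous 3-cocycle on $\bG(\CC)$ bounded by $v_3$, and hence a homomorphism $\vol:H_3(\bG(\CC))\to\R$. Given $\rho:\pi_1M\to\bG(\CC)$, the bounded class pulls back to $H_b^3(M)$. This space is isometric to $H^3_b(M,\partial M)$, because tori have amenable fundamental group. Evaluation on the fundamental class defines $\vol(\rho)$. The holonomy of a hyperbolic manifold $M$ has volume $\vol(M)$. For the following theorem see \cite{BBI}, and also \cite{Fr}.

\begin{theorem}\label{t:volrig}
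For every $\rho$ we have $|\vol(\rho)|\le\vol(M)$. If $M$ is hyperbolic and equality holds, then $\rho$ is conjugate to the holonomy of $M$ by an isometry of $\HH^3$.
\end{theorem}

It will be convenient to replace relative classes by absolute ones. Let $M^+$ be the complex obtained from $M$ by attaching along each $T_a$ the mapping torus $X_a$ of the doubling map of $T_a$. Thus $\pi_1X_a=\Z[\frac12]^2\rtimes\Z$. Doubling acts on $H_2(T_a)$ as multiplication by $4$, so $H_3(X_a)=0$ and $3[T_a]=0$ in $H_2(X_a)$. There is therefore a unique class
$$z_M\in H_3(M^+)$$
whose image in $H_3(M^+,\coprod X_a)=H_3(M,\partial M)$ is three times the fundamental class. We also write $z_M$ for its image in $H_3(\pi_1M^+)$. If $M$ is closed, then $M^+=M$ and $z_M=3[M]$.

Suppose that $\rho$ extends to $\rho^+:\pi_1M^+\to\bG(\CC)$. The groups $\pi_1X_a$ are amenable, so the pull-back of the bounded volume class lifts to $H_b^3(M^+,\coprod X_a)$. The lift restricts to the class in $H_b^3(M,\partial M)$ used above. Hence
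\begin{equation}\label{e:three}
\vol(\rho^+_*z_M)=3\vol(\rho).
\end{equation}

\section{Volume and reduction modulo primes}

\subsection{The \'etale Chern class}
Let $\ell$ be a prime. For a commutative ring $R$ in which $\ell$ is invertible, the second \'etale Chern class defines a homomorphism
$$c_\ell:H_3(\SL(R))\to H^1(R,\Z_\ell(2)):=\varprojlim H^1_{\text{\'et}}(\operatorname{Spec}R,\mu_{\ell^n}^{\otimes2})$$
that is natural in $R$; see \cite{Sou}. Here $\SL(R)$ is the stable special linear group. For a field, the target is continuous Galois cohomology with coefficients in $\Z_\ell$, on which the Galois group acts by the square of the cyclotomic character. We apply $c_\ell$ to classes in $H_3(\bG(R))$ by means of the adjoint representation $\bG\to\SL_3$.

For a number field $L$, the Hurewicz map identifies $K_3(L)\otimes\Q$ with $H_3(\SL(L);\Q)$. We write $[w]\in K_3(L)\otimes\Q$ for the image of $w\in H_3(\bG(L))$. Two facts from $K$-theory will be used.

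\begin{theorem}\label{t:K}
Let $L\subset\CC$ be a number field.
\begin{enumerate}
\item For every prime $\ell$, the map $c_\ell$ induces an isomorphism
$$K_3(L)\otimes\Q_\ell\to H^1(L,\Z_\ell(2))\otimes\Q.$$
\item There is a linear map $K_3(L)\otimes\Q\to\R$ that sends $[w]$ to $\vol(w)$ for every $w\in H_3(\bG(L))$.
\end{enumerate}
\end{theorem}

Part (1) is due to Soul\'e \cite{Sou}, Levine \cite{Lev}, and Merkurjev and Suslin \cite{MS}. The map in (2) is a multiple of the Borel regulator, since the Borel class restricts to a non-zero multiple of the volume class on $\bG(\CC)$; see \cite{NY} and \cite{BBI2}.

The next lemma is a form of the well-known rigidity of these classes. Let $\Pi$ be a finitely generated group and let $z\in H_3(\Pi)$. Partition the reduced variety $\Hom(\Pi,\bG)$ over $\overline\Q\subset\CC$ into finitely many smooth, connected, affine, locally closed subvarieties $Y_1,\dots,Y_n$. Choose points $\sigma_j\in Y_j(\overline\Q)$, and let $L\subset\CC$ be any number field over which all the $Y_j$ and $\sigma_j$ are defined. Put
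$$w_j=(\sigma_j)_*z\in H_3(\bG(L)).$$

\begin{lemma}\label{l:const}${}$
\begin{enumerate}
\item If $E\supseteq L$ is a field and $\rho\in Y_j(E)$, then $c_\ell(\rho_*z)$ is the restriction to $E$ of $c_\ell(w_j)$.
\item If $\rho\in Y_j(\CC)$, then $\vol(\rho_*z)=\vol(w_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=Y_j$, regarded as a variety over $L$. There is an exact sequence
$$H^1(L,\Z_\ell(2))\to H^1(Y,\Z_\ell(2))\to H^1(Y_{\overline\Q},\Z_\ell(2))^{\Gal(\overline\Q/L)}.$$
The module $H^1(Y_{\overline\Q},\Z_\ell)$ is torsion-free, and since $Y$ is smooth its Frobenius weights lie in $\{1,2\}$; see \cite{Del}. After twisting by $2$ the weights are negative, so the last group in the sequence vanishes. Thus the class in $H^1(Y,\Z_\ell(2))$ defined by $z$ and the tautological representation comes from $L$. Evaluation at $\sigma_j$ identifies it as $c_\ell(w_j)$, and evaluation at $\rho$ gives (1).

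For $\rho\in Y_j(\overline\Q)$, assertion (2) follows from (1) and Theorem \ref{t:K}. Such points are dense in $Y_j(\CC)$ in the classical topology, and $\vol(\rho_*z)$ is continuous in $\rho$.
\end{proof}

\subsection{A local-to-global principle}
We say that a prime $\p$ of a number field $K$, lying over $p$, has \emph{degree one} if $K_\p=\Q_p$. For a finite extension $E$ of $\Q_p$, we write $\OO_E$ for the ring of integers and $k_E$ for the residue field. The group $H_3(\bG(k_E))$ is finite, so it is a $\wh\Z$-module.

\begin{proposition}\label{p:key}
Let $\Pi$ be a finitely generated group, let $z\in H_3(\Pi)$ and let $d\in\wh\Z$. Let $K\subset\CC$ be a number field, let $m$ be a positive integer, and let $w\in H_3(\bG(\OO_K[\frac1m]))$ be a class with $\vol(w)\neq0$.

Suppose that for all but finitely many primes $\p$ of $K$ of degree one we are given a finite extension $E=E_\p$ of $K_\p$ and a homomorphism $\rho_\p:\Pi\to\bG(\OO_E)$ such that, after reduction,
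$$(\rho_\p)_*z=d\,w\quad\text{in }H_3(\bG(k_E)).$$
Then $d\in\Z$. Moreover, for some $\p$ there is an embedding $E_\p\to\CC$, equal to the inclusion on $K$, under which $\vol((\rho_\p)_*z)=d\vol(w)$.
\end{proposition}

\begin{proof}
Take $Y_j$, $w_j$ and $L$ as above, with $K\subseteq L$. Let $\PP$ be a prime of $L$ of degree one lying over one of the given primes $\p$. Then $L\subset L_\PP=K_\p\subseteq E$, so $\rho_\p\in Y_j(E)$ for some $j=j(\PP)$. Let $I$ be the set of indices that occur in this way.

Fix a finite set of primes $\Sigma$. Put $\Z_\Sigma=\prod_{\ell\in\Sigma}\Z_\ell$ and $c=(c_\ell)_{\ell\in\Sigma}$. Let $\mathcal G=\Gal(\overline\Q/L)$, and let $\chi:\mathcal G\to\Z_\Sigma^\times$ be the cyclotomic character. Define
$$\epsilon_j=c(w_j)-d\,c(w)\in H^1(\mathcal G,\Z_\Sigma(2)).$$
We claim that $\epsilon_j$ is torsion for some $j\in I$.

Suppose that $\PP$ does not lie over a prime in $\Sigma$, and put $j=j(\PP)$. Reduction gives an isomorphism $H^1(\OO_E,\Z_\Sigma(2))\cong H^1(k_E,\Z_\Sigma(2))$. The hypothesis and the naturality of $c$ therefore imply that $c((\rho_\p)_*z)=d\,c(w)$ over $\OO_E$, and hence over $E$. By Lemma \ref{l:const}(1), $\epsilon_j$ vanishes over $E$. Restriction from $L_\PP$ to a finite Galois extension containing $E$ is injective, by the inflation-restriction sequence, because $\Z_\Sigma(2)$ has no non-zero invariants over that extension. So $\epsilon_j$ vanishes on the decomposition groups at $\PP$.

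Represent each $\epsilon_j$ by a continuous cocycle, which we denote by the same letter. The set
$$Z_j=\{\tau\in\mathcal G\ :\ \epsilon_j(\tau)\in(\chi(\tau)^2-1)\Z_\Sigma\}$$
is closed, since $\Z_\Sigma$ is compact. We have just seen that $\bigcup_{j\in I}Z_j$ contains the decomposition groups at all but finitely many primes of degree one. By Chebotarev's theorem these groups have dense union, so $\bigcup_{j\in I}Z_j=\mathcal G$.

On $\mathcal H=\ker\chi$ each $\epsilon_j$ is a homomorphism, with kernel $Z_j\cap\mathcal H$. Finitely many closed subgroups cover $\mathcal H$, so one of them is open. Since $\Z_\Sigma$ is torsion-free, the corresponding $\epsilon_j$ vanishes on $\mathcal H$. Its class therefore comes from $H^1(\chi(\mathcal G),\Z_\Sigma(2))$. The group $\chi(\mathcal G)$ is abelian, so this cohomology group is annihilated by $\chi(\tau)^2-1$ for every $\tau$. As $\chi(\mathcal G)$ is open in $\Z_\Sigma^\times$, we can choose $\tau$ so that every component of $\chi(\tau)^2-1$ is non-zero. This proves the claim.

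Since $I$ is finite, a single $j\in I$ works for every $\Sigma$. Let $d_\ell\in\Z_\ell$ be the components of $d$. Theorem \ref{t:K}(1) gives
$$[w_j]=d_\ell[w]\quad\text{in }K_3(L)\otimes\Q_\ell,\text{ for every prime }\ell.$$
By Theorem \ref{t:K}(2), $[w]\ne0$. Both $[w]$ and $[w_j]$ are rational vectors, so $[w_j]=t[w]$ for some $t\in\Q$, and $d_\ell=t$ for every $\ell$. Thus $t$ is an integer, $d=t$, and $\vol(w_j)=d\vol(w)$.

Finally, choose $\PP$ with $j(\PP)=j$, and extend the inclusion $L\subset\CC$ to an embedding of abstract fields $E\to\CC$. Then $\rho_\p$ becomes a point of $Y_j(\CC)$, and Lemma \ref{l:const}(2) completes the proof.
\end{proof}

\section{The proof of Theorems A and C}

By Theorem \ref{t:volrig}, the following statement implies Theorem \ref{A}.

\begin{theorem}\label{t:realA}
Let $\Phi:\wh{\pi_1M}\to\wh\G$ be proper, of degree $d$. Then $d\in\Z$. Moreover, there exist a prime $p$, a field embedding $\Q_p\subset\CC$ and a continuous homomorphism $\hat\iota:\wh\G\to\bG(\Z_p)$ such that
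\begin{enumerate}
\item the restriction of $\hat\iota$ to $\G$ is the inclusion $\G<\bG(\CC)$;
\item the representation $\rho=\hat\iota\circ\Phi:\pi_1M\to\bG(\CC)$ extends to $\pi_1M^+$, and $\vol(\rho)=d\vol(N)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By local rigidity we may suppose that the lattice $\G$ lies in $\bG(K)$ for a number field $K\subset\CC$. Choose $h_i\in\bG(K)$ with $P_i\subset U_i:=h_iUh_i^{-1}$, and put $t_i=h_i\,\mathrm{diag}(2,1)\,h_i^{-1}$. Conjugation by $t_i$ doubles the elements of $U_i$, so sending the stable letters to the $t_i$ extends the inclusion of $\G$ to $\pi_1N^+$. Choose $m$, divisible by $6$, so that $\bG(\OO_K[\frac1m])$ contains $\G$ and the $h_i$. Let $w\in H_3(\bG(\OO_K[\frac1m]))$ be the image of $z_N$. By (\ref{e:three}), $\vol(w)=3\vol(N)$.

Let $\p\nmid m$ be a prime of degree one. The inclusion $\G\to\bG(\Z_p)$ extends to a continuous map $\hat\iota_\p:\wh\G\to\bG(\Z_p)$, which sends $\overline P_i$ into $U_i(\Z_p)$. Extend $\hat\iota_\p\circ\Phi$ to a homomorphism
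$$\rho_\p:\pi_1M^+\to\bG(\Z_p)$$
by sending the stable letter of $\pi_1X_a$ to $\hat\iota_\p(g_a)\,t_{i(a)}\,\hat\iota_\p(g_a)^{-1}$.

We check that $(\rho_\p)_*z_M=d\,w$ in $H_3(\bG(\F_p))$. Let $B_i=U_i(\F_p)\rtimes\Z$, where the generator of $\Z$ acts by doubling, and map $B_i$ to $\bG(\F_p)$ by sending this generator to $t_i$. We have $H_2(\Z/p)=0$, and doubling acts on $H_3(\Z/p)=\Z/p$ as multiplication by $4$. Since $p\neq3$, it follows that $H_3(B_i)=0$. Hence
$$H_3(\bG(\F_p))\to H_3(\bG(\F_p),\{B_i\})$$
is injective. Let $q$ be the reduction of $\G$ modulo $\p$. By the definition of $z_M$ and $z_N$, the images of $(\rho_\p)_*z_M$ and $w$ in the relative group are the images of $3[M]_q$ and $3[N]_q$ respectively. The required equality now follows from (\ref{e:deg}).

Apply Proposition \ref{p:key} with $\Pi=\pi_1M^+$, $z=z_M$ and $E_\p=\Q_p$. It shows that $d\in\Z$, and provides a prime $\p$ and an embedding $\Q_p\subset\CC$ for which $\vol((\rho_\p)_*z_M)=3d\vol(N)$. By (\ref{e:three}), $\hat\iota=\hat\iota_\p$ has the stated properties.
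\end{proof}

\noindent{\bf Proof of Theorem \ref{Cthm}.}
Choose $K$ and $m$ with $\G<\bG(\OO_K[\frac1m])$, and let $w$ be the image of $[N]$. For all but finitely many $\p$ of degree one, the hypothesis provides a homomorphism $\pi_1M\to\bG(\F_p)$ that sends $[M]$ to the reduction of $w$. The scheme $\Hom(\pi_1M,\bG)$ is of finite type over $\Z$, so it is flat over $\Z_p$ for all but finitely many $p$. For these primes, every $\F_p$-point lifts to an $\OO_E$-point for some finite extension $E$ of $\Q_p$. Proposition \ref{p:key}, with $d=1$, now gives a representation $\pi_1M\to\bG(\CC)$ of volume $\vol(N)$, and Theorem \ref{t:volrig} applies. \qed

\section{Eisenstein classes}

In this section we show that the restrictions of a cohomology class to the cusps of a hyperbolic manifold satisfy a linear relation in which every cusp point appears.

Let $V=\mathrm{Sym}^4(\CC^2)$, with the invariant symmetric bilinear form determined by $\<v^4,w^4\>=\det(v,w)^4$. After twisting by $\det^{-2}$, this is a representation of $\bG$ defined over $\Z$. The cohomology $H^*(\Lambda;V)$ of a torsion-free Kleinian group $\Lambda$ is computed by the $\Lambda$-equivariant $V$-valued differential forms on $\HH^3$. A closed 1-form $\alpha$ corresponds to the cocycle $\gamma\mapsto\int_o^{\gamma o}\alpha$, where $o$ is a base point.

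In upper half-space coordinates $(z,t)$, define
$$\omega=(ze_1+e_2)^4\,dz,\qquad\theta=e_1^4\,d\bar z.$$
These forms are closed and $U(\CC)$-equivariant. So for $\xi=ge_1$, with $g\in\bG(\CC)$, the translates $\omega_\xi=g\cdot\omega$ and $\theta_\xi=g\cdot\theta$ depend only on $\xi$. We orient the horospheres centred at $\xi$ by transporting the orientation of the $z$-plane.

\begin{lemma}\label{l:int}
There is a constant $\kappa\ne0$ such that, whenever $\xi$ and $\eta$ are linearly independent and $S$ is a horosphere centred at $\xi$,
$$\int_S\<\omega_\eta\wedge\omega_\xi\>=\frac{\kappa}{\det(\xi,\eta)^{6}}\qquad\text{and}\qquad\int_S\<\omega_\eta\wedge\theta_\xi\>=0.$$
\end{lemma}

\begin{proof}
We may assume that $\xi=e_1$ and $\eta=ce_2$, where $c=\det(\xi,\eta)$. Translating $\omega$ by $\left(\begin{smallmatrix}0&-1/c\\ c&0\end{smallmatrix}\right)$ gives
$$\omega_\eta=(c\zeta e_2-c^{-1}e_1)^4\,d\zeta,\qquad \zeta=\frac{-\bar z}{c^2(|z|^2+t^2)}.$$
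We have
$$\det(ze_1+e_2,\ c\zeta e_2-c^{-1}e_1)=\frac{t^2}{c(|z|^2+t^2)},\qquad\frac{\partial\zeta}{\partial\bar z}=\frac{-t^2}{c^2(|z|^2+t^2)^2}.$$
On $S$ the coordinate $t$ is constant, so
$$\<\omega_\eta\wedge\omega\>=\frac{t^{10}}{c^6(|z|^2+t^2)^6}\,dz\wedge d\bar z.$$
This gives the first formula, with $\kappa=-2\pi i/5$. The second integrand is $c^4\zeta^4\,d\zeta\wedge d\bar z$. It is integrable, and the rotation $z\mapsto e^{i\psi}z$ multiplies it by $e^{-6i\psi}$, so its integral is zero.
\end{proof}

Now let $\Lambda$ be a torsion-free non-uniform lattice, let $\X$ be its set of cusp points, and fix a decoration $\xi$. We abbreviate $\omega_{\xi(x)}$ and $\theta_{\xi(x)}$ to $\omega_x$ and $\theta_x$. Let $T_x$ be the quotient by $\Lambda_x$ of a horosphere centred at $x$.

The groups $H^0(T_x;V)$ and $H^2(T_x;V)$ have dimension one, so $H^1(T_x;V)$ has dimension two. Since
$$\<\omega\wedge\theta\>=dz\wedge d\bar z,\qquad\<\omega\wedge\omega\>=\<\theta\wedge\theta\>=0,$$
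the classes $\omega_x$ and $\theta_x$ form a basis. For $\alpha\in H^1(\Lambda;V)$, let $a_x(\alpha)$ be the coefficient of $\omega_x$ in the restriction of $\alpha$ to $T_x$, and put
$$b_x(\alpha)=\int_{T_x}\<\alpha\wedge\omega_x\>.$$
Both are $\Lambda$-invariant functions of $x$. For any two classes,
\begin{equation}\label{e:pair}
\int_{T_x}\<\alpha\wedge\alpha'\>=a_x(\alpha')b_x(\alpha)-a_x(\alpha)b_x(\alpha').
\end{equation}

\begin{proposition}\label{p:eis}${}$
\begin{enumerate}
\item For every $\Lambda$-invariant function $f:\X\to\CC$ there is a class $E_f\in H^1(\Lambda;V)$ with $a_x(E_f)=f(x)$ for all $x$.
\item For every $\alpha\in H^1(\Lambda;V)$ and every $x\in\X$,
$$b_x(\alpha)=\kappa\sum_{y\in\Lambda_x\backslash(\X\ssm x)}\frac{a_y(\alpha)}{\det(\xi(x),\xi(y))^6}.$$
Moreover $\sum_y|\det(\xi(x),\xi(y))|^{-6}<\infty$, where the sum is over the same set.
\end{enumerate}
\end{proposition}

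\begin{proof}
Give the flat bundle $\HH^3\times V$ its usual equivariant Hermitian metric. At the point $(z,t)$ the vector $ze_1+e_2$ has norm $t^{1/2}$, so the norm of $\omega$ is a constant multiple of $t^3$. By homogeneity the same is true of each of its covariant derivatives. Let $t_y$ be the corresponding height function for $\xi(y)$. The classical Eisenstein series $\sum_{y\in\X}t_y^s$ converges locally uniformly for $s>2$; see \cite[Chapter 3]{EGM}. Therefore
$$E_f=\sum_{y\in\X}f(y)\,\omega_y$$
converges absolutely to a smooth, closed, equivariant form.

Pair $E_f$ with $\theta_x$ or $\omega_x$ and integrate over $T_x$. The group $\Lambda_x$ acts freely on $\X\ssm x$, so the terms in each orbit combine to give one of the integrals in Lemma \ref{l:int}, and the resulting series converges absolutely. In the pairing with $\theta_x$ only the term $y=x$ survives, which proves (1). The pairing with $\omega_x$ proves (2) for $\alpha=E_f$; taking $f=1$ gives the assertion about convergence.

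For general $\alpha$, put $f(y)=a_y(\alpha)$ and $\beta=\alpha-E_f$. Then $a_x(\beta)=0$ for all $x$. Let $h$ be any invariant function, and apply Stokes' theorem to the closed form $\<\beta\wedge E_h\>$ on a compact core of $\Lambda\backslash\HH^3$. By (\ref{e:pair}),
$$\sum_{x\in\Lambda\backslash\X}h(x)\,b_x(\beta)=0.$$
Since $h$ is arbitrary, $b_x(\alpha)=b_x(E_f)$ for all $x$.
\end{proof}

\section{The proof of Theorem B}

Assume the hypotheses of Theorem \ref{B}. The degree is non-zero, so $\partial M\ne\emptyset$ by \S\ref{ss:degree}. Take $\Q_p\subset\CC$, $\hat\iota$ and $\rho$ as in Theorem \ref{t:realA}. Then $|\vol(\rho)|=\vol(M)$, so by Theorem \ref{t:volrig} we may use $\rho$ to identify $\pi_1M$ with a lattice $\Delta<\bG(\CC)$. With this identification,
\begin{equation}\label{e:section}
\hat\iota(\Phi(\delta))=\delta\qquad\text{for all }\delta\in\Delta.
\end{equation}

Let $\X\subset\wh\X$ and $\xi$ be as in \S\ref{ss:cusps}. Since $\hat\iota(\overline P_i)$ lies in the unipotent group containing $P_i$, the formula $\xi(gx)=\hat\iota(g)\xi(x)$ extends $\xi$ to all of $\wh\X$.

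Let $\Y=\coprod_a\Delta/\pi_1T_a$ be the set of cusp points of $\Delta$. Properness provides a $\Phi$-equivariant map
$$\phi:\Y\to\wh\X,\qquad\delta\,\pi_1T_a\mapsto\Phi(\delta)g_a\overline P_{i(a)}.$$
By (\ref{e:section}), the composition $\xi\circ\phi$ is $\Delta$-equivariant. In particular $\xi(\phi y)$ is fixed by $\Delta_y$, so it lies over $y$. Thus $\xi\circ\phi$ is a decoration of $\Y$, which we use from now on, and $\phi$ is injective.

\begin{proposition}\label{p:pairs}
For any two points $x,y\in\Y$, the points $\phi x$ and $\phi y$ lie on a common leaf of $\wh\X$.
\end{proposition}

\noindent{\bf Proof of Theorem \ref{B}.}
By Proposition \ref{p:pairs} and Lemma \ref{l:leaves}, the unique leaf through two points of $\phi(\Y)$ contains all of $\phi(\Y)$. After conjugating $\Phi$, and conjugating $\Delta$ correspondingly, we may assume that this leaf is $\X$. For $\delta\in\Delta$, the intersection $\Phi(\delta)\X\cap\X$ contains $\phi(\Y)$. So $\Phi(\delta)\in\G$ by Lemma \ref{l:leaves}(1), and then $\Phi(\delta)=\delta$ by (\ref{e:section}). Thus $\Phi$ is induced by an inclusion of lattices $\Delta<\G$, that is, by a covering. \qed

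\subsection{Transporting cohomology classes}
It remains to prove Proposition \ref{p:pairs}. Fix $x\in\Y$. After conjugating $\Phi$ we may assume that $x_0:=\phi x$ lies in $\X$. Put $P=\G_{x_0}$.

\begin{lemma}\label{l:transport}
There is a constant $\lambda\in\CC$ with the following property. Let $W<\wh\G$ be an open subgroup containing $\overline P$, and put $\G'=\G\cap W$ and $\Delta'=\Delta\cap\Phi^{-1}(W)$. Let $f:\wh\X\to\CC$ be $W$-invariant, and let $E_f\in H^1(\G';V)$ be the class that Proposition \ref{p:eis} associates to $f|_\X$. Then there is a class $\alpha\in H^1(\Delta';V)$ such that
$$a_y(\alpha)=f(\phi y)\ \text{ for all }y\in\Y,\qquad\text{and}\qquad b_x(\alpha)=\lambda\,b_{x_0}(E_f).$$
\end{lemma}

\begin{proof}
Call a function on a profinite space \emph{admissible} if it is a finite $\CC$-linear combination of continuous $\Q_p$-valued functions. Expanding the coefficients in a basis of $\CC$ over $\Q_p$ shows that two admissible functions which agree on a dense subset are equal. We use the same word for $V$-valued functions with admissible coordinates. The composition of $\hat\iota$ with a regular function on $\bG(\CC)$ is admissible.

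Let $\wh\G$ act on $V$ through $\hat\iota$, and let $V(\Z_p)\subset V$ be the standard $\Z_p$-form. A cocycle $\G'\to V(\Z_p)$ defines a homomorphism to the profinite group $V(\Z_p)\rtimes\bG(\Z_p)$, so it extends to a continuous cocycle on $W=\wh{\G'}$. Since $\G'$ is finitely presented, every cocycle $\G'\to V$ is a $\CC$-linear combination of such cocycles. Hence $E_f$ is represented by the restriction of an admissible cocycle $u:W\to V$. By (\ref{e:section}), $u\circ\Phi$ is a cocycle for the given action of $\Delta'$ on $V$. Let $\alpha$ be its class.

We compute $u$ on the stabiliser of a point $v\in\X$. Choose coordinates in which $\xi(v)=e_1$. Then $\hat\iota(\gamma)$, for $\gamma\in\overline\G_v$, is a translation $z\mapsto z+s(\gamma)$. Let $s^*:\overline\G_v\to\CC$ be the admissible homomorphism that agrees on $\G_v$ with the complex conjugate of $s$. It exists because $\G_v\cong\Z^2$ and $\overline\G_v\cong\wh\Z^2$, and it does not depend on $W$ or $f$. Put
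$$\Omega(s)=\int_0^s(ze_1+e_2)^4\,dz,$$
which is a polynomial in $s$.

The restriction of $E_f$ to $\G'_v$ is $f(v)\omega+b\theta$ for some $b\in\CC$. So on $\G'_v$ the cocycle $u$ differs by a coboundary from
\begin{equation}\label{e:local}
\gamma\mapsto f(v)\,\Omega(s(\gamma))+b\,s^*(\gamma)\,e_1^4.
\end{equation}
The function (\ref{e:local}), the coboundary and $u$ are all admissible. The same identity therefore holds on the closure of $\G'_v$, which is the stabiliser $W_v$.

Every point of $\wh\X$ has the form $gv$ with $g\in W$ and $v\in\X$, and conjugation by $g$ changes $u$ only by a coboundary. So the description (\ref{e:local}) also holds on $W_{gv}$, in the coordinates obtained by applying $\hat\iota(g)$, and with $f(gv)=f(v)$ as the first coefficient.

Now let $y\in\Y$. We have $\Phi(\Delta'_y)\subseteq W_{\phi y}$, so we can pull back (\ref{e:local}). By (\ref{e:section}), $s\circ\Phi$ is the translation coordinate on $\Delta_y$, which we again call $s$. Since $s(\Delta_y)$ is a lattice in $\CC$, there are constants $\mu,\nu$ with $s^*\circ\Phi=\mu s+\nu\bar s$ on $\Delta_y$. The cocycle $s\,e_1^4$ is the coboundary of $e_1^3e_2$. Hence $\alpha$ restricts on $\Delta'_y$ to
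$$f(\phi y)\,\omega+\nu b\,\theta,$$
and $a_y(\alpha)=f(\phi y)$.

Finally take $y=x$ and $v=x_0$. Here $\Delta'_x=\Delta_x$ and $\G'_{x_0}=P$, and $\nu$ does not depend on $W$ or $f$. The formula for $b_x(\alpha)$ follows, with
$$\lambda=\nu\cdot\frac{\operatorname{area}(\CC/s(\Delta_x))}{\operatorname{area}(\CC/s(P))}.$$
\end{proof}

\noindent{\bf Proof of Proposition \ref{p:pairs}.}
For $v\in\wh\X$ put $D(v)=\det(\xi(x_0),\xi(v))^6$. This function is constant on the orbits of $\overline P$. It is non-zero on $\X\ssm x_0$ and on $\phi(\Y\ssm x)$.

Let $W$ and $f$ be as in Lemma \ref{l:transport}. Applying Proposition \ref{p:eis}(2) to $\alpha$ and to $E_f$, we obtain
\begin{equation}\label{e:main}
\sum_{y'\in\Delta_x\backslash(\Y\ssm x)}\frac{f(\phi y')}{D(\phi y')}\ =\ \lambda\sum_{v\in P\backslash(\X\ssm x_0)}\frac{f(v)}{D(v)}.
\end{equation}

Fix $y\ne x$ and let $O=\overline P\cdot\phi y$. Choose a descending sequence of open normal subgroups $W_n<\wh\G$ with trivial intersection. Apply (\ref{e:main}) with $W=W_n\overline P$ and with $f$ the characteristic function of $W\cdot\phi y$. These functions decrease to the characteristic function of $O$. Both series converge absolutely when $f=1$, and $\lambda$ does not depend on $n$. By dominated convergence, (\ref{e:main}) holds for the characteristic function of $O$.

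For this function, every non-zero term on the left equals $1/D(\phi y)$, and there is at least one such term. So the right side is non-zero, and $O$ meets $\X$. In other words $\phi y\in g\X$ for some $g\in\overline P$. The leaf $g\X$ also contains $gx_0=\phi x$. \qed

\section{Related results}

We first prove the two corollaries stated in the introduction.

\medskip
\noindent{\bf Proof of Corollary \ref{c:finite}.}
By Lemma \ref{l:const}(2) and (\ref{e:three}), the representations of $\pi_1M$ that extend to $\pi_1M^+$ have only finitely many volumes. By Theorem \ref{t:realA}, $\deg\Phi\cdot\vol(N)$ is one of these numbers. The volumes of hyperbolic 3-manifolds are bounded away from zero, so there are finitely many possibilities for the non-zero integer $\deg\Phi$, and hence for $\vol(N)$. By the theorem of J\o rgensen and Thurston \cite[Chapter 6]{Th}, only finitely many hyperbolic 3-manifolds have a given volume. \qed

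\medskip
\noindent{\bf Proof of Corollary \ref{c:knots}.}
Let $M$ and $N$ be the exteriors of $K$ and $J$. For each finite quotient $q:\pi_1N\to Q$, consider the homomorphisms $\pi_1M\to Q$ that send the meridian and longitude of $K$ to the images under $q$ of those of $J$. These form an inverse system of non-empty finite sets. A point of the inverse limit is a homomorphism $\Phi:\wh{\pi_1M}\to\wh{\pi_1N}$ that preserves meridian and longitude. It is proper, and by \S\ref{ss:degree} it has degree one.

Theorem \ref{A} gives $\vol(J)\le\vol(K)$. If the volumes are equal, Theorem \ref{B} provides a covering $M\to N$, which must be a homeomorphism. Knots are determined by their exteriors \cite{GL}, so $J$ and $K$ are equivalent. The last assertion follows in the same way from Corollary \ref{c:finite}. \qed

\begin{remark}\label{r:xu}
Let $\Phi$ be an isomorphism between the profinite completions of two hyperbolic 3-manifold groups with cusps. Wilton and Zalesskii \cite{WZ} showed that $\Phi$ matches the conjugacy classes of the closures of the peripheral subgroups. So $\Phi$ and $\Phi^{-1}$ are proper, and their degrees are units. By Theorem \ref{A} the degrees are $\pm1$ and the volumes agree, and by Theorem \ref{B}, $\Phi$ is induced by a homeomorphism up to conjugacy. This recovers the case of \cite{Xu} concerning manifolds with cusps.
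\end{remark}

\begin{example}\label{e:wild}
Some hypothesis on $N$ is needed in Theorem \ref{A}. For the 3-torus, every element of $\wh\Z$ is the degree of an endomorphism of $\wh\Z^3$.

For hyperbolic $N$, let $M_0=N\#(S^1\times S^2)$. Define $\Phi$ on $\pi_1M_0=\G*\Z$ to be the inclusion on $\G$ and to send the generator of $\Z$ to any element of $\wh\G\ssm\G$. This map has degree one. Its image on $\pi_1M_0$ properly contains $\G$, and $\G$ is co-Hopfian, so the image is not conjugate into $\G$. Since $\vol(M_0)=\vol(N)$, the hyperbolicity of $M$ cannot be dropped from Theorem \ref{B}. Nor can the equality of volumes: there is a hyperbolic manifold with a map of degree one onto $M_0$, obtained by surgery on a null-homotopic hyperbolic knot as in \cite{BW}, and one can compose this map with $\Phi$.
\end{example}

We finish with a formula for the volume of a closed hyperbolic 3-manifold. Regard $\wh\G$ as an abstract group, and let $\mathcal Z$ be the group of integral 3-cycles in its bar complex. For $z\in\mathcal Z$, let $|z|_1$ be the sum of the absolute values of the coefficients. Each such cycle has a class in the continuous homology group $H_3(\wh\G;\wh\Z)\cong\wh\Z$.

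\begin{thmA}\label{D}
Let $N$ be a closed hyperbolic 3-manifold and let $\G=\pi_1N$. The image of $\mathcal Z$ in $H_3(\wh\G;\wh\Z)$ is the infinite cyclic group generated by $[N]$. If $\deg z\in\Z$ denotes the image of $z$, with respect to either generator of this group, then
$$\vol(N)=v_3\,\inf\left\{\frac{|z|_1}{|\deg z|}\ :\ z\in\mathcal Z,\ \deg z\ne0\right\}.$$
\end{thmA}

\begin{proof}
A cycle $z$ is supported in a finitely generated subgroup $\Pi<\wh\G$, and its class is $d[N]$ for some $d\in\wh\Z$. Apply Proposition \ref{p:key} to the restrictions to $\Pi$ of the maps $\hat\iota_\p$ from the proof of Theorem \ref{t:realA}, taking $w$ to be the image of $[N]$. We conclude that $d\in\Z$ and that $d\vol(N)=\vol(\rho_*z)$ for some $\rho:\Pi\to\bG(\CC)$. Hence $|d|\vol(N)\le v_3|z|_1$. The opposite bound on the infimum is obtained from cycles supported in $\G$, because $\vol(N)=v_3\|N\|$.
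\end{proof}

\end{document}
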